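\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\cs}{\mathbin{\#}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CFD}{\widehat{\mathit{CFD}}}

\title{The Ozsv\'ath--Szab\'o tau-invariant of arbitrary satellites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a formula for the $\tau$ invariant of satellite knots that holds for every pattern. If $P$ has winding number $p\geq 0$, then $\tau(P(K))-p\tau(K)$ is determined by a finite list of inequalities involving $\tau(K)$ and boundedly many terms of the standard complex of $K$. A formula for $\varepsilon$ follows. We also show that any two knots can be labeled $K$ and $J$ so that $\tau(P(K))\leq\tau(P(J))$ for all patterns $P$ at once, and that every satellite operator preserves the resulting order.
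\end{abstract}

\maketitle

\section{Introduction}

The behavior of the concordance invariant $\tau$~\cite{OS03} under satellite operations has been worked out one family of patterns at a time. There are formulas for Whitehead doubles~\cite{Hed07}, cables~\cite{Hom14a}, the Mazur pattern and its relatives~\cite{Lev16,Bod24,PX24}, 1-bridge braids~\cite{CH23}, many L-space patterns~\cite{CZZ25}, and, in work of Eldridge, all braided and squeezed patterns~\cite{Eld26}. In each of them the companion $K$ enters only through $\tau(K)$ and Hom's invariant $\varepsilon(K)$. For general patterns these two numbers are not enough (Example~\ref{ex:deep}). We give a formula that holds for all patterns.

Our satellites are untwisted, since twists can be absorbed into the pattern. As $\tau$ ignores orientations, we orient each pattern so that its winding number $p$ is nonnegative. Dai, Hom, Stoffregen, and Truong~\cite{DHST21} encode the $\varepsilon$-equivalence class of a knot $K$ by a finite sequence $a(K)=(a_1,\dots,a_n)$ of nonzero integers, which we pad with zeros. Order the integers by
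\[
 -1<^! -2<^! -3<^!\cdots<^! 0<^!\cdots<^! 3<^! 2<^! 1,
\]
and order sequences lexicographically. Then $\varepsilon(K)$ is the sign of $a_1$, and $a(K)\geq^! a(J)$ if and only if $\varepsilon(K\cs -J)\geq 0$. Write $a^{[k]}(K)$ for the first $k$ terms of $a(K)$. A \emph{threshold condition of depth $k$} on $K$ is a condition of one of the forms
\[
 \tau(K)\leq t \ \text{ and }\ a^{[k]}(K)\geq^!\theta,
 \qquad\text{or}\qquad
 \tau(K)\leq t \ \text{ and }\ a^{[k]}(K)>^!\theta,
\]
where $t\in\Z\cup\{\infty\}$ and $\theta\in\Z^k$.

\begin{theorem}\label{thm:formula}
Let $P$ be any pattern, with winding number $p\geq 0$. There are finitely many threshold conditions $\Theta_1,\dots,\Theta_r$ and integers $c_1,\dots,c_r$ such that, for every knot $K$,
\[
 \tau(P(K))=p\,\tau(K)+\min\{\,c_i : K\text{ satisfies }\Theta_i\,\}.
\]
\end{theorem}

Roberts showed that the function
\[
 F_P(K)=\tau(P(K))-p\,\tau(K)
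\]
is bounded~\cite{Rob12}, and Hom showed that it depends only on the $\varepsilon$-equivalence class of $K$~\cite{Hom14b}. These classes form a group of infinite rank. Theorem~\ref{thm:formula} says that any one pattern sees only finitely many yes-or-no facts about the companion, and it says what those facts look like. The formulas of depth one include those of Hedden, Hom, Levine, and Eldridge cited above. When $p\neq0$, our proof reduces the determination of $F_P$ to a finite computation from a bordered Heegaard diagram of $P$ (Remark~\ref{rem:effective}). When $p=0$ it gives no explicit bound on the size of the thresholds. There is a corresponding result for $\varepsilon$.

\begin{corollary}\label{cor:epsilon}
For any pattern $P$, the value of $\varepsilon(P(K))$ is determined by which of finitely many threshold conditions $K$ satisfies.
\end{corollary}

The first step in the proof is a pair of inequalities in which the pattern appears only through its winding number.

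\begin{theorem}\label{thm:comparison}
Let $P$ be any pattern, with winding number $p\geq0$.
\begin{enumerate}
\item If $\tau(K)\geq\tau(J)$ and $\varepsilon(K\cs-J)\leq 0$, then
\[ \tau(P(K))-\tau(P(J))\geq p\,(\tau(K)-\tau(J)). \]
\item If $\tau(K)>\tau(J)$, then
\[ \tau(P(K))-\tau(P(J))\geq p\,(\tau(K)-\tau(J)-1). \]
\end{enumerate}
\end{theorem}

Taking $J$ to be the unknot $U$ gives an analogue of Schubert's genus inequality: if $\tau(K)>0$, then
\begin{equation}\label{eq:schubert}
 g_4(P(K))\geq\tau(P(K))\geq\tau(P(U))+p\,(\tau(K)-1).
\end{equation}
The bound on $\tau$ has no error term involving the wrapping number, and it is sharp for every $p$ (Example~\ref{ex:sharp}).

Write $K\preceq J$ if either $\tau(K)<\tau(J)$, or $\tau(K)=\tau(J)$ and $\varepsilon(K\cs-J)\geq0$. This is a total order on $\varepsilon$-equivalence classes. It differs from Hom's order, which satellite operators do not preserve.

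\begin{theorem}\label{thm:order}
For knots $K$ and $J$, the following are equivalent:
\begin{enumerate}
\item $K\preceq J$;
\item $\tau(P(K))\leq\tau(P(J))$ for every pattern $P$;
\item $P(K)\preceq P(J)$ for every pattern $P$.
\end{enumerate}
\end{theorem}

In particular, two patterns never disagree about which of two companions gives the larger value of $\tau$. The case of equality is Hom's characterization of $\varepsilon$-equivalence~\cite{Hom14b}. Sato has studied a partial order on $\nu^+$-equivalence classes in a similar spirit~\cite{Sat18}. Because our order is total, it applies to the iterates of any pattern. Ray found families of winding number one patterns with distinct iterates~\cite{Ray15}, and we obtain the following general criterion.

\begin{corollary}\label{cor:iterates}
If $P$ has nonzero winding number and $\varepsilon(P(K)\cs-K)\neq0$, then no two of the knots $K, P(K), P(P(K)),\dots$ are concordant.
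\end{corollary}

The formulas of~\cite{Eld26} were motivated by Hedden's conjecture that satellites induce only the obvious homomorphisms of the concordance group~\cite{HP21}. We do not settle that conjecture. We do show that Miller's $\tau$ obstruction~\cite{Mil23} needs to be tested on only one companion and its mirror (Corollary~\ref{cor:test}).

The proofs use bordered Heegaard Floer homology~\cite{LOT18}, but we never compute the module of a pattern. We vary the type D structure of the companion instead. Its essential summand is a single curve, in the language of~\cite{HRW24}, and the maps we use between such curves are the graph maps of representation theory~\cite{CB89,ALP16}. Guth and Kang give a general correspondence between maps of knot complexes and maps of type D structures~\cite{GK26}. The main point is Lemma~\ref{lem:pump}, a pigeonhole argument showing that a pattern can see only a bounded distance along the curve. It is modeled on the functorial filtration method for string modules~\cite{BR87}.

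Section~\ref{sec:strings} sets up the algebra, Section~\ref{sec:compare} proves Theorems~\ref{thm:comparison} and~\ref{thm:order}, and Section~\ref{sec:formula} proves the formulas. Applications and examples occupy the last two sections.

\section{Strings and satellites}\label{sec:strings}

\subsection{Strings and their maps}

We work over $\F=\Z/2$. Rename the non-idempotent basis elements of the torus algebra as
\[
 r_{01}=\rho_1,\quad r_{12}=\rho_2,\quad r_{23}=\rho_3,\quad
 r_{02}=\rho_{12},\quad r_{13}=\rho_{23},\quad r_{03}=\rho_{123}.
\]
Then $r_{ij}r_{jk}=r_{ik}$, and all other products of these elements vanish.

A \emph{string} is a finite connected graph of the following kind. Each vertex is either \emph{even}, with two \emph{ports} numbered $0$ and $2$, or \emph{odd}, with ports numbered $1$ and $3$. Each edge joins two ports with different numbers, and each port meets at most one edge. So a string is an arc or a loop. An edge joining port $i$ of $x$ to port $j>i$ of $y$ is directed from $x$ to $y$ and labeled $r_{ij}$. We regard a string as a type D structure, with the even vertices in idempotent $\iota_0$, the odd vertices in $\iota_1$, and a term $r_{ij}\otimes y$ in $\delta^1x$ for each such edge.

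Set $h(\rho_1)=-\frac12$ and $h(\rho_2)=h(\rho_3)=\frac12$, and extend additively to products. A \emph{height function} on a string is a function $h$ on its vertices with $h(y)=h(x)+h(r)$ for each edge from $x$ to $y$ labeled $r$. The only label of negative height is $\rho_1$, and in a directed path it can be followed only by $\rho_2$ or $\rho_{23}$. Hence
\begin{equation}\label{eq:path}
 h(y)\geq h(x)-\tfrac12\quad\text{whenever there is a directed path from $x$ to $y$.}
\end{equation}

Leave a vertex by one of its ports and walk along the string, ignoring directions. The \emph{ray} from that port is the sequence of numbers of the ports at which we arrive, ended by the symbol $*$ if we come to a port with no edge. Rays from ports with the same number are compared lexicographically, where the possible symbols after leaving by port $i$ are ordered by
\begin{equation}\label{eq:ports}
 i+1<\dots<3<*<0<\dots<i-1.
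\end{equation}
For example, the greatest ray from a port $0$ is $*$, and the least is $1*$.

\begin{lemma}\label{lem:graph}
Let $x\in N$ and $x'\in N'$ be vertices of the same parity in two strings. Suppose that at each of the two ports, the ray from $x$ is at most the ray from $x'$, with equality only if the rays are finite. Pair $x$ with $x'$, and continue pairing vertices in both directions for as long as the rays agree. Then there is a type D homomorphism $f\colon N\to N'$ which is the sum of
\begin{itemize}
\item a term $v\mapsto 1\otimes v'$ for each pair $(v,v')$, and
\item at most one \emph{correction} $y\mapsto r_{jj'}\otimes y'$ in each direction, where $y$ and $y'$ are the first vertices at which the rays differ, reached at ports $j$ and $j'$.
\end{itemize}
If the strings have height functions, then every term $v\mapsto r\otimes v'$ of $f$ satisfies $h(v')=h(v)+h(r)+\sigma$, where $\sigma=h(x')-h(x)$ is the \emph{shift} of $f$.
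\end{lemma}

\begin{proof}
The differential of the morphism $v\mapsto 1\otimes v'$ has one term for each edge into $v$ and one for each edge out of $v'$. An edge along which the rays agree therefore contributes the same term twice. Now suppose that the rays first differ when we leave a pair $(v,v')$ by port $i$, and that their next symbols are $j$ and $j'$.

If $v'$ has an outgoing edge at this port, then \eqref{eq:ports} forces $i<j<j'$ as integers, and the term $v\mapsto r_{ij'}\otimes y'$ is left over. If $v$ has an incoming edge, then $j<j'<i$, and the term $y\mapsto r_{ji}\otimes v'$ is left over. In either case the leftover term is the differential of $y\mapsto r_{jj'}\otimes y'$, because products through the other ports of $y$ and $y'$ vanish. In the remaining cases nothing is left over and no correction is needed. The statement about heights follows from the additivity of $h$.
\end{proof}

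\subsection{The string of a knot}

Let $a(K)=(a_1,\dots,a_n)$. By~\cite[Theorems~1.3 and~6.1, Corollary~6.2]{DHST21}, $n$ is even, $a_{n+1-i}=-a_i$, and the knot Floer complex of $K$ over $\F[W,Z]/(WZ)$ is homotopy equivalent to one with the following \emph{standard complex} as a direct summand. It has generators $x_0,\dots,x_n$. The generators $x_{i-1}$ and $x_i$ are joined by an arrow of length $|a_i|$, which is horizontal for odd $i$ and vertical for even $i$, and which points to $x_{i-1}$ if $a_i>0$ and to $x_i$ if $a_i<0$. The vertical and horizontal homologies are generated by $\xi=x_0$ and $\eta=x_n$, which have Alexander gradings $\tau(K)$ and $-\tau(K)$.

By~\cite[Theorems~11.26 and~A.11]{LOT18}, $\CFD$ of the $0$-framed exterior of $K$ then has a loop $N_K$ as a direct summand. Its even vertices are the $x_i$. Each arrow from $x$ to $y$ of length $l$ is replaced by a chain with $l$ odd vertices, and $\xi$ is joined to $\eta$ by an \emph{unstable chain} with $2|t|$ odd vertices, where $t=\tau(K)$. Here are the chains, with the words obtained by reading them from the left and from the right.
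\[
\begin{array}{llll}
\text{vertical} & x\xrightarrow{\rho_1}\bullet\xleftarrow{\rho_{23}}\cdots\xleftarrow{\rho_{23}}\bullet\xleftarrow{\rho_{123}}y & 1^l0 & 3^l0\\[2pt]
\text{horizontal} & x\xrightarrow{\rho_3}\bullet\xrightarrow{\rho_{23}}\cdots\xrightarrow{\rho_{23}}\bullet\xrightarrow{\rho_2}y & 3^l2 & 1^l2\\[2pt]
\text{unstable, }t>0 & \xi\xrightarrow{\rho_1}\bullet\xleftarrow{\rho_{23}}\cdots\xleftarrow{\rho_{23}}\bullet\xleftarrow{\rho_3}\eta & 1^{2t}2 & 3^{2t}0\\[2pt]
\text{unstable, }t=0 & \xi\xrightarrow{\rho_{12}}\eta & 2 & 0\\[2pt]
\text{unstable, }t<0 & \xi\xrightarrow{\rho_{123}}\bullet\xrightarrow{\rho_{23}}\cdots\xrightarrow{\rho_{23}}\bullet\xrightarrow{\rho_2}\eta & 3^{2|t|}2 & 1^{2|t|}0
\end{array}
\]
The loop $N_K$ depends only on $a(K)$. It has a height function with $h(\eta)=0$, and the Alexander grading of $x_i$ is $h(x_i)-\tau(K)$. Along each chain the height is monotone.

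We call the ray from port $0$ of $\eta$ the \emph{inner ray}, and the ray from port $2$ the \emph{outer ray}. The inner ray visits $x_{n-1},x_{n-2},\dots$ in turn. The outer ray crosses the unstable chain and then visits $x_0,x_1,\dots$.

\begin{lemma}\label{lem:rays}
If $a(K)<^!a(J)$, then the inner ray of $N_K$ is less than that of $N_J$. The same holds for the outer rays if $\tau(K)>\tau(J)$, or if $\tau(K)=\tau(J)$ and $a(K)<^!a(J)$.
\end{lemma}

\begin{proof}
By \eqref{eq:ports}, for all $l,m\geq1$ we have
\begin{align*}
 1^l0<1^m2<2<3^m2<3^l0 &\quad\text{from port $0$,}\\
 3^l2<3^m0<0<1^m0<1^l2 &\quad\text{from port $2$.}
\end{align*}
In each line the first word increases with $l$ and the last decreases with $l$. So if we assign $-l$ to a chain read from the source of its arrow, $+l$ to a chain read from the target, and $0$ to an unstable chain, then chains with different values are ordered by $<^!$. By the symmetry of $a(K)$, the inner ray reads the values $a_1,\dots,a_n,0$. So does the outer ray after it passes $\xi$. Finally, the unstable words in the second line decrease as $t$ increases.
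\end{proof}

\subsection{The pattern}

Fix a pattern $P$ with winding number $p\geq0$. Let $\mathit{CFA}^-(P)$ be its $\mathcal A_\infty$ module over $\F[W]$, computed from an admissible doubly pointed bordered diagram, and let $M$ be the result of setting $W=1$. We use the following facts from~\cite[Section~11.4]{LOT18} and~\cite[Section~2]{Lev16}.

First, $M$ is finite dimensional and bounded. It is homotopy equivalent to the module $M_0$ of the solid torus, which has a single generator $u$, in idempotent $\iota_0$, and the operations $m(u,\rho_3,\rho_{23},\dots,\rho_{23},\rho_2)=u$.

Second, there is a function $\alpha$ on the generators of $M$ such that, if $W^de'$ appears in $m_{k+1}(e,r_1,\dots,r_k)$, then
\begin{equation}\label{eq:alpha}
 \alpha(e')=\alpha(e)-p\sum\nolimits_i h(r_i)+d\ \geq\ \alpha(e)-p\sum\nolimits_i h(r_i).
\end{equation}

Third, the box tensor product of $\mathit{CFA}^-(P)$ with $\CFD$ of the exterior of $K$ computes $\mathit{HFK}^-(P(K))$. Here $W$ has Alexander grading $-1$, and for $y\in N_K$,
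\begin{equation}\label{eq:alexander}
 A(e\otimes y)=\alpha(e)+p\,(h(y)-\tau(K)).
\end{equation}
The function $h$ on the algebra is the last coordinate of the grading of~\cite{LOT18}, so the graded pairing theorem gives \eqref{eq:alexander} up to an additive constant. By~\cite[Proposition~2.2]{Lev16} the constant does not depend on $K$, and we absorb it into $\alpha$.

\begin{definition}
A string $N$ is \emph{admissible} if it has no directed cycle, every even vertex except exactly one, called $\eta$, is an end of a horizontal chain, and it has a height function. We normalize by $h(\eta)=0$.
\end{definition}

If $\varepsilon(K)\neq0$, then $N_K$ is admissible, since a vertical chain prevents a directed cycle. For admissible $N$, the complex $M_0\boxtimes N$ is spanned by the even vertices, and its differential follows the horizontal chains. Its homology is $\F$, and a cycle is nonzero in homology exactly when it contains $\eta$. So the complex $E(N)=M\boxtimes N$ also has homology $\F$.

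Give the generator $e\otimes y$ of $E(N)$ the \emph{level} $-\alpha(e)-p\,h(y)$. By \eqref{eq:alpha}, the generators of level at most $s$ span a subcomplex $E_s(N)$. Define
\[
 F(N)=\min\{\,s : H_*(E_s(N))\to H_*(E(N))\text{ is nonzero}\,\}.
\]

\begin{proposition}\label{prop:pairing}
If $\varepsilon(K)\neq0$, then $F_P(K)=F(N_K)$.
\end{proposition}

\begin{proof}
The number $-\tau(P(K))$ is the largest Alexander grading of a nontorsion class in $\mathit{HFK}^-(P(K))$. This module has rank one, and $H_*(E(N_K))\neq0$, so the summand complementary to $N_K$ contributes only torsion. By \eqref{eq:alexander}, setting $W=1$ identifies the part of $\mathit{CFA}^-(P)\boxtimes N_K$ in grading $-s-p\tau(K)$ with $E_s(N_K)$. A cycle there is nontorsion exactly when it survives in $H_*(E(N_K))$.
\end{proof}

Fix homotopy equivalences $\phi\colon M\to M_0$ and $\psi\colon M_0\to M$, and an integer $c$ with $|\alpha|\leq c$. For admissible $N$, let $g=(\psi\boxtimes\id)(u\otimes\eta)$, and let $\Phi\colon E(N)\to\F$ be the coefficient of $u\otimes\eta$ in $\phi\boxtimes\id$. Then $g$ generates $H_*(E(N))$, and $\Phi$ is a chain map detecting that generator. The cycle $g$ is a sum over directed paths starting at $\eta$, and $\Phi(e\otimes y)$ is a sum over directed paths from $y$ to $\eta$. So \eqref{eq:path} gives
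\begin{equation}\label{eq:bounded}
 |F(N)|\leq c+p/2 .
\end{equation}

\begin{lemma}\label{lem:shift}
Let $f\colon N\to N'$ be a map as in Lemma~\ref{lem:graph} between admissible strings, with shift $\sigma$. Then $\id\boxtimes f$ carries $E_s(N)$ into $E_{s-p\sigma}(N')$. It is nonzero on $H_*(E(N))$ if and only if $u\otimes\eta'$ appears in $(\id\boxtimes f)(u\otimes\eta)$, and in that case $F(N')\leq F(N)-p\sigma$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:alpha}. For the second, the strings are bounded type D structures, so $\phi\boxtimes\id$ commutes with $\id\boxtimes f$ up to homotopy~\cite[Section~2.4]{LOT18}.
\end{proof}

There are two ways for $u\otimes\eta'$ to appear in $(\id\boxtimes f)(u\otimes\eta)$:
\begin{enumerate}
\item[(A)] $\eta$ is paired with $\eta'$;
\item[(B)] a directed path from $\eta$ to $y$, a correction $y\mapsto r\otimes y'$, and a directed path from $y'$ to $\eta'$ together spell a word $\rho_3,\rho_{23},\dots,\rho_{23},\rho_2$.
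\end{enumerate}

\section{Comparing companions}\label{sec:compare}

\begin{lemma}\label{lem:monotone}
Let $N$ and $N'$ be admissible. If the inner and outer rays of $N$ are at most those of $N'$, with equality only for finite rays, then $F(N')\leq F(N)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:graph} at $\eta$ and $\eta'$, so that $\sigma=0$. The pair $(\eta,\eta')$ occurs only once, since a second occurrence would make the rays equal and periodic. There is no contribution of type (B), because the word would have positive height, while $h(\eta)=h(\eta')$ and $\sigma=0$. Now use Lemma~\ref{lem:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
For any knot $T$, the operation $L\mapsto P(-T\cs L)$ is given by a pattern of winding number $p$, and it takes $T\cs K$ to a knot concordant to $P(K)$. Replacing $K$ and $J$ by $T\cs K$ and $T\cs J$, we may assume that $t=\tau(K)$ and $t'=\tau(J)$ are positive. Then $\varepsilon(K)$ and $\varepsilon(J)$ are nonzero, so Proposition~\ref{prop:pairing} applies.

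Part (1) asserts that $F(N_J)\leq F(N_K)$ when $t\geq t'$ and $a(K)\leq^!a(J)$. If $a(K)=a(J)$, then $N_K=N_J$. Otherwise the claim follows from Lemmas~\ref{lem:rays} and~\ref{lem:monotone}.

For (2), suppose $t>t'$. Number the odd vertices of the two unstable chains $\mu_1,\dots,\mu_{2t}$ and $\mu'_1,\dots,\mu'_{2t'}$, starting next to $\eta$ and $\eta'$. From port $3$, the rays of $\mu_2$ and $\mu_1'$ begin with $1$ and $2$. From port $1$, they begin with $3^{2t-2}0$ and $3^{2t'-1}0$. In both cases the first ray is smaller, so Lemma~\ref{lem:graph} gives a map pairing $\mu_2$ with $\mu_1'$. It has shift $-1$, it pairs only odd vertices, and its only correction is $\mu_1\mapsto\rho_2\otimes\eta'$. This gives exactly one contribution of type (B). Therefore $F(N_J)\leq F(N_K)+p$, which is (2).
\end{proof}

We will use two cases of Hom's cabling formula~\cite[Theorem~1]{Hom14a}:
\begin{equation}\label{eq:cable}
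 \big(\tau(L_{2,1}),\,\tau(L_{2,-1})\big)=
 \begin{cases}
 (2\tau(L),\,2\tau(L)-1)&\text{if }\varepsilon(L)=1,\\
 (2\tau(L)+1,\,2\tau(L))&\text{if }\varepsilon(L)=-1,\\
 (0,0)&\text{if }\varepsilon(L)=0.
 \end{cases}
\end{equation}
In the last case $\tau(L)=0$. It follows that $K\preceq J$ if and only if $\tau((K\cs-J)_{2,1})\leq0$.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Theorem~\ref{thm:comparison}, with the roles of $K$ and $J$ exchanged, shows that (1) implies (2). To see that (2) implies (3), we follow~\cite{Hom14b} and consider the pattern $Q$ with $Q(L)=(P(L)\cs-P(J))_{2,1}$. The knot $Q(J)$ is slice, so (2) gives $\tau(Q(K))\leq0$, and hence $P(K)\preceq P(J)$. Finally, (1) is the case of (3) in which $P$ is the core of the solid torus.
\end{proof}

\section{Arbitrary patterns}\label{sec:formula}

\subsection{What a pattern can see}

We show that $F(N)$ depends only on a bounded part of $N$ near $\eta$. Set
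\[
 R=2c+2\qquad\text{and}\qquad L_0=(2R+1)\,2^{\dim M}.
\]
The first lemma disposes of the part of a ray beyond a very high or very low vertex.

\begin{lemma}\label{lem:window}
Suppose $p\geq1$. Let $N$ and $N'$ be admissible arcs. Suppose that their rays from one port of $\eta$ are equal, and that their rays from the other port agree up to and including a vertex $v$ with $|h(v)|>R$. Then $F(N)=F(N')$.
\end{lemma}

\begin{proof}
Let $N_0$ be the component of $N\setminus\{v\}$ containing $\eta$. By \eqref{eq:bounded}, it suffices to show that for $|s|\leq c+p/2$, whether $F(N)\leq s$ depends only on $N_0$.

Suppose $h(v)<-R$. If there is a directed path from $y$ to $v$, possibly trivial, then $h(y)<-2c-\frac32$ by \eqref{eq:path}. Every generator $e\otimes y$ then has level greater than $s$. So no path through $v$ contributes to the differential of $E_s(N)$, or to the restriction of $\Phi$ to $E_s(N)$. Thus $E_s(N)$ is the direct sum of the part over $N_0$ and a complex on which $\Phi$ vanishes. We have $F(N)\leq s$ exactly when $\Phi$ is nonzero on the homology of the first summand, and this depends only on $N_0$.

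Suppose $h(v)>R$. If there is a directed path from $v$ to $y$, then $h(y)>2c+\frac32$, and every generator $e\otimes y$ lies in $E_s(N)$. So the part of $E(N)/E_s(N)$ over $N_0$ is a direct summand, and it contains the image of $g$. We have $F(N)\leq s$ exactly when this image is a boundary, and again this depends only on $N_0$.
\end{proof}

A ray may also wander for a long time at bounded height, and when $p=0$ heights give no control at all. The next lemma handles both situations. Suppose that an admissible arc $N$ ends at an even vertex $v$ whose port $0$ is free. Let $N^v$ be the admissible arc obtained by attaching an edge $v\xrightarrow{\rho_1}z$ to a new vertex $z$. From port $0$ of $v$, the arc $N$ has the greatest possible ray and $N^v$ has the least. In particular, $F(N)\leq F(N^v)$.

\begin{lemma}\label{lem:pump}
Suppose that the outer ray of $N$ begins with a complete unstable chain, and that more than $L_0$ horizontal chains lie between $\eta$ and $v$. Then $F(N^v)=F(N)$.
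\end{lemma}

\begin{proof}
Suppose instead that $s=F(N)<F(N^v)$. Let $v_1,v_2,\dots$ be the ends, farther from $\eta$, of the horizontal chains between $\eta$ and $v$. Let $N_i$ be the admissible arc obtained by deleting everything beyond $v_i$, and write $N_i^\circ=N_i^{v_i}$, with new vertex $z_i$. Lemma~\ref{lem:monotone} gives
\begin{equation}\label{eq:gap}
 F(N_i)\leq s<F(N_i^\circ)\qquad\text{for all }i.
\end{equation}
If $p\geq1$, Lemma~\ref{lem:window} then forces $|h(v_i)|\leq R$. Heights of even vertices are integers, so for any $p$ the numbers $p\,h(v_i)$ take at most $2R+1$ values.

Choose $g_i\in H_*(E_s(N_i))$ mapping to the generator of $H_*(E(N_i))$. The vertex $z_i$ is a sink, so there is an exact sequence
\[
 0\to Z_i\to E_s(N_i^\circ)\to E_s(N_i)\to0,
\]
where $Z_i$ is spanned by the generators $e\otimes z_i$ of level at most $s$. We regard $Z_i$ as a subcomplex of $M\iota_1$. As such, it depends only on $p\,h(v_i)$. Let $o_i\in H_*(Z_i)$ be the image of $g_i$ under the connecting map. There are at most $L_0$ possibilities for the pair $(p\,h(v_i),o_i)$, so we can find $i\neq j$ with
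\[
 p\,h(v_i)=p\,h(v_j)\qquad\text{and}\qquad o_i=o_j .
\]

Compare $N_j^\circ$ and $N_i^\circ$ at $v_j$ and $v_i$. The rays from port $0$ are both $1*$. The rays from port $2$ are finite, so after exchanging $i$ and $j$ if necessary, Lemma~\ref{lem:graph} gives a map $N_j^\circ\to N_i^\circ$ pairing $v_j$ with $v_i$. Its shift satisfies $p\sigma=0$. It sends $z_j$ to $z_i$, and the induced map of quotients is the corresponding map $f\colon N_j\to N_i$. We obtain a map of exact sequences which is the identity from $Z_j$ to $Z_i$. Hence the class
\[
 g_i+(\id\boxtimes f)_*g_j\in H_*(E_s(N_i))
\]
has connecting image $o_i+o_j=0$, and it lifts to $H_*(E_s(N_i^\circ))$.

We claim that $f$ induces zero on $H_*(E(N_j))$. Given this, the class above maps to the generator of $H_*(E(N_i))$, so its lift is nonzero in $H_*(E(N_i^\circ))$. Then $F(N_i^\circ)\leq s$, contradicting \eqref{eq:gap}.

To prove the claim we use Lemma~\ref{lem:shift}. There is no contribution of type (A), because $v_i$ and $v_j$ are at different distances from $\eta$. Suppose there is one of type (B). At least one of its two paths is nontrivial. The arcs $N_i$ and $N_j$ have the same unstable chain at $\eta$, say with parameter $t$ and with odd vertices $\mu_1,\mu_2,\dots$ numbered from $\eta$. If the first path is nontrivial, it leaves $\eta$ by $\rho_3$, so $t>0$. If the second is nontrivial, it enters $\eta$ by $\rho_2$, so $t<0$. Thus exactly one is nontrivial, and it runs along the unstable chain.

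If $t>0$, the correction is $\mu_b\mapsto\rho_2\otimes\eta$ for some $b$, so $f$ pairs $\mu_{b+1}$ with $\mu_1$. If $t<0$, the correction is $\eta\mapsto\rho_3\otimes\mu_b$, so $f$ pairs $\mu_1$ with $\mu_{b+1}$. In either case this is the last pair in the direction of $\eta$. In the other direction the two copies of the chain are offset by $b\geq1$, so the pairing stops when the first of them ends. Hence $f$ pairs only odd vertices. This is impossible, since it pairs $v_j$ with $v_i$.
\end{proof}

\subsection{The \texorpdfstring{$\tau$}{tau} invariant of satellites}

Set $k=2L_0+2$. Suppose $\varepsilon(K)\neq0$, let $n$ be the length of $a(K)$, and let $q=\min(n,k)$. Let $S(K)$ be the arc whose inner ray is that of $N_K$ stopped at $x_{n-q}$, and whose outer ray is that of $N_K$ stopped at $x_{q-1}$. A vertex of $N_K$ visited by both rays gives two different vertices of $S(K)$.

Each ray of $S(K)$ contains $q/2$ horizontal chains and stops at the end of the last one. So $S(K)$ is admissible, and both of its ends are even with port $0$ free. Let $S^\circ(K)$ be the result of attaching an edge $\rho_1$ at both ends. By Lemma~\ref{lem:monotone},
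\[
 F(S(K))\leq F(N_K)\leq F(S^\circ(K)).
\]

\begin{lemma}\label{lem:truncate}
If $n\geq k$, or if $p\geq1$ and $N_K$ has a vertex with $|h|>R$, then $F(S(K))=F_P(K)=F(S^\circ(K))$.
\end{lemma}

\begin{proof}
If $n\geq k$, apply Lemma~\ref{lem:pump} at one end and then at the other. If $n<k$, each ray of $S(K)$ visits every even vertex of $N_K$ other than $\eta$. One of these has $|h|>R$, because heights are monotone along chains. So we may apply Lemma~\ref{lem:window} at each end instead.
\end{proof}

The function $F_P$ is bounded. This follows from \eqref{eq:bounded}, since all knots with $\varepsilon=0$ give the same value by Theorem~\ref{thm:comparison}(1). We now choose an integer $T>0$. If $p\geq1$, let $T=R$. If $p=0$, Theorem~\ref{thm:comparison}(2) shows that $F_P(K)\geq F_P(J)$ whenever $\tau(K)>\tau(J)$. Since $F_P$ attains its maximum and minimum, we may choose $T$ so that $F_P$ is constant on the knots with $\tau\geq T$, and also on those with $\tau\leq-T$. Let $\bar\tau(K)$ be the point of $[-T,T]$ closest to $\tau(K)$.

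\begin{proposition}\label{prop:finite}
If $\bar\tau(J)\leq\bar\tau(K)$ and $a^{[k]}(J)\geq^!a^{[k]}(K)$, then $F_P(J)\leq F_P(K)$.
\end{proposition}

\begin{proof}
Note that if $a^{[k]}(J)=a^{[k]}(K)$ but $a(J)\neq a(K)$, then both sequences have length at least $k$, and $S(J)$ and $S(K)$ have the same inner ray.

First suppose $\tau(J)\leq\tau(K)$. If $a(J)\geq^!a(K)$, we are done by Theorem~\ref{thm:comparison}(1). Otherwise we are in the situation just noted. The outer rays of $S(J)$ and $S(K)$ are equal if $\tau(J)=\tau(K)$, and otherwise that of $S(K)$ is smaller, because of the unstable chains. The claim follows from Lemmas~\ref{lem:monotone} and~\ref{lem:truncate}.

Now suppose $\tau(J)>\tau(K)$. Then both numbers are at least $T$, or both are at most $-T$. If $p=0$, we are done by the choice of $T$. If $p\geq1$, the outer rays of $N_J$ and $N_K$ run together along their unstable chains to a vertex with $|h|>R$. In particular, Lemma~\ref{lem:truncate} applies to both knots.

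The inner ray of $S^\circ(K)$ is at most that of $S(J)$. This follows from Lemma~\ref{lem:rays} if $a^{[k]}(J)>^!a^{[k]}(K)$, and from the first paragraph otherwise. Let $N$ be the admissible arc with the inner ray of $S(J)$ and the outer ray of $S^\circ(K)$. Lemmas~\ref{lem:window} and~\ref{lem:monotone} give
\[
 F_P(J)=F(S(J))=F(N)\leq F(S^\circ(K))=F_P(K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The ordered set $(\Z,<^!)$ is isomorphic to the compact set $\{0,\pm1,\pm\frac12,\pm\frac13,\dots\}$ of real numbers. So every nonempty subset of $\Z^k$ has an infimum in the lexicographic order.

The pair $(F_P(K),\bar\tau(K))$ takes finitely many values $(c_i,t_i)$. Let $X_i\subset\Z^k$ be the set of all $a^{[k]}(K)$ for knots $K$ giving the $i$th value, and let $\theta_i=\inf X_i$. Let $\Theta_i$ be the condition that $\bar\tau(K)\leq t_i$ and
\[
 a^{[k]}(K)\geq^!\theta_i\ \text{ if }\theta_i\in X_i,
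 \qquad
 a^{[k]}(K)>^!\theta_i\ \text{ if }\theta_i\notin X_i.
\]
The inequality $\bar\tau(K)\leq t_i$ is vacuous if $t_i=T$, and otherwise it is equivalent to $\tau(K)\leq t_i$. So $\Theta_i$ is a threshold condition.

If $J$ satisfies $\Theta_i$, then $a^{[k]}(J)$ is at least some element of $X_i$, so $F_P(J)\leq c_i$ by Proposition~\ref{prop:finite}. On the other hand, $J$ satisfies the condition $\Theta_i$ for which $(c_i,t_i)=(F_P(J),\bar\tau(J))$. Hence $F_P(J)$ is the stated minimum.
\end{proof}

\begin{remark}\label{rem:effective}
The numbers $R$ and $k$ can be read from a bordered diagram for $P$. Suppose $p\geq1$. Only finitely many loops $N_K$ fail the hypothesis of Lemma~\ref{lem:truncate}. For all the others, $F_P(K)=F(S(K))$. By Lemma~\ref{lem:window}, this depends only on the two rays of $S(K)$ up to their first vertices with $|h|>R$. These truncated rays contain boundedly many chains, each of bounded length. So $F_P$ is determined by computing $F(N)$ for an explicit finite collection of strings, together with $F_P(U)=\tau(P(U))$.
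\end{remark}

\subsection{The \texorpdfstring{$\varepsilon$}{epsilon} invariant of satellites}

As in~\cite{Hom14a,Lev16,Eld26}, we recover $\varepsilon$ from the $\tau$ invariants of cables. Let $C_{2,\pm1}\circ P$ denote the pattern taking $K$ to $(P(K))_{2,\pm1}$. It has winding number $2p$.

\begin{proof}[Proof of Corollary~\ref{cor:epsilon}]
By \eqref{eq:cable}, every knot $L$ satisfies
\[
 \varepsilon(L)=4\tau(L)-\tau(L_{2,1})-\tau(L_{2,-1}).
\]
When $L=P(K)$, the multiples of $\tau(K)$ cancel, leaving
\[
 \varepsilon(P(K))=4F_P(K)-F_{C_{2,1}\circ P}(K)-F_{C_{2,-1}\circ P}(K).
\]
Now apply Theorem~\ref{thm:formula} to each of the three patterns.
\end{proof}

\section{Iterates and homomorphisms}

\begin{proof}[Proof of Corollary~\ref{cor:iterates}]
By hypothesis, $K$ and $P(K)$ are distinct in the total order. Suppose $K\prec P(K)$; the other case is the same with the inequalities reversed. By Theorem~\ref{thm:order},
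\[
 K\prec P(K)\preceq P^2(K)\preceq\cdots,
\]
so $\varepsilon(P^m(K)\cs-K)\neq0$ for all $m\geq1$.

Suppose that $P^i(K)$ is concordant to $P^i(P^m(K))$. Cochran, Davis, and Ray proved that a pattern of winding number $w\neq0$ acts injectively on knots modulo $\Z[1/w]$-homology concordance~\cite{CDR14}. Applied to $P^i$, this shows that $P^m(K)\cs-K$ is slice in a rational homology ball. Such a knot has $\varepsilon=0$ (see~\cite[Section~1]{Lev16}), a contradiction.
\end{proof}

If $P$ induces a homomorphism of the concordance group, then $F_P$ is bounded and additive, and so it vanishes. This is Miller's obstruction~\cite[Proposition~5.4]{Mil23}.

\begin{corollary}\label{cor:test}
For every pattern $P$ there is a knot $K_P$ such that
\[
 F_P(K_P)\leq F_P(K)\leq F_P(-K_P)\qquad\text{for all }K.
\]
In particular, $K\mapsto\tau(P(K))$ is additive if and only if $F_P(K_P)=F_P(-K_P)=0$.
\end{corollary}

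\begin{proof}
Let $K_0$ and $K_1$ minimize and maximize $F_P$. Let $L$ be whichever of $K_0$ and $-K_1$ has the greater sequence. The $(2,-5)$-cable $J_0$ of $T_{2,3}$ has $\tau=-1$ and $\varepsilon=1$ by~\cite{Hom14a}. Let $K_P$ be the connected sum of $L$ with many copies of $J_0$. Then $a(K_P)\geq^!a(K_0)$ and $\tau(K_P)\leq\tau(K_0)$, while $a(-K_P)\leq^!a(K_1)$ and $\tau(-K_P)\geq\tau(K_1)$. Theorem~\ref{thm:comparison}(1) gives $F_P(K_P)\leq F_P(K_0)$ and $F_P(-K_P)\geq F_P(K_1)$.
\end{proof}

\section{Examples and non-examples}

We first write some known formulas in the form of Theorem~\ref{thm:formula}. All have depth one. The inequality $a_1\geq^!-1$ is vacuous, and we omit it.

\begin{example}
For the positive Whitehead double, $F_P(K)$ is $0$ if $\tau(K)\leq0$, and $1$ otherwise~\cite{Hed07}. For the Mazur pattern it is $0$ if $\tau(K)\leq0$ and $a_1\geq^!0$, and $1$ otherwise~\cite{Lev16}. For the closure of a braid of index $p$ and writhe $w$, Eldridge's formula~\cite{Eld26} corresponds to the three conditions
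\[
 a_1>^!0,\qquad a_1\geq^!0,\qquad\text{no condition},
\]
with the constants $\frac12(w-p+1)$, $\tau(P(U))$, and $\frac12(w+p-1)$. That the middle constant lies between the other two is a case of the bounds of Hedden and Raoux~\cite{HR23}. Given Eldridge's formula, it also follows from Theorem~\ref{thm:comparison}(1), by comparing $U$ with knots having $\tau=0$ and $\varepsilon=\pm1$.
\end{example}

\begin{example}\label{ex:deep}
Thresholds can occur at the class of any knot. Given $J$, let $P_J$ be the pattern with $P_J(K)=(K\cs-J)_{2,1}$. Its winding and wrapping numbers are both $2$. By \eqref{eq:cable},
\[
 F_{P_J}(K)=\begin{cases}-2\tau(J)&\text{if }a(K)\geq^!a(J),\\ -2\tau(J)+1&\text{otherwise.}\end{cases}
\]
The knots $T_{3,4}$ and $T_{2,7}$ both have $\tau=3$ and $\varepsilon=1$, but their sequences begin with $(1,-2)$ and $(1,-1)$. For $J=T_{3,4}$, their satellites have $\tau=0$ and $\tau=1$. So no formula in $\tau(K)$ and $\varepsilon(K)$ alone can hold for all patterns.

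Now take $J=T_{2,2m+1}$, whose sequence is $(1,-1)$ repeated $m$ times. The knot $T_{2,2m-1}$ satisfies every threshold condition of depth at most $2m-2$ that $J$ does, but it gives a larger value of $F_{P_J}$. So the depth in Theorem~\ref{thm:formula} cannot be bounded in terms of the wrapping number.
\end{example}

\begin{example}\label{ex:sharp}
Let $Q$ be the Mazur pattern and $\overline Q$ its mirror. If $\tau(K)>0$ and $\varepsilon(K)=1$, then $\tau(\overline Q(K))=\tau(K)-1$ and $\varepsilon(\overline Q(K))=-1$ by~\cite{Lev16}. Since $\overline Q(U)=U$, this operator does not preserve Hom's order. For $p\geq1$, let $P$ take $K$ to the $(p,-1)$-cable of $\overline Q(K)$. Then $P(U)=U$, and Hom's cabling formula gives
\[
 \tau(P(K))=p\,(\tau(K)-1).
\]
So Theorem~\ref{thm:comparison}(2) and the bound on $\tau$ in \eqref{eq:schubert} are sharp for every $p\geq1$. For $p=0$, the trivial pattern gives equality.
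\end{example}

\end{document}
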